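\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\pf}{\noindent{\bf Proof:\ }}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\head}[1]{\medskip\noindent$\bullet$ {\bf #1}\medskip}

\title{Closed Magnetic Geodesics and GW Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This paper shows that Gromov--Witten invariants of large genus can force a Hamiltonian system with two degrees of freedom to have infinitely many closed orbits on one energy level. As the main application, we solve the multiplicity problem for closed magnetic geodesics on the two-torus at almost every energy. We begin by describing this problem.

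Fix a Riemannian metric and a smooth function $\kappa$ on $T^2$. A magnetic geodesic of speed $v>0$ is a curve of geodesic curvature $\kappa/v$. These curves are the projections of the orbits of $H=|p|^2/2$ on $T^*T^2$, with the symplectic form twisted by $\kappa\,dA$. The problem, which goes back to Arnold and Novikov ([A], [N]; see [G]), is how many of the magnetic geodesics of a given speed are closed. If the metric is flat and $\kappa$ has no zeros, the flow has a cross-section, and there are infinitely many by the Conley conjecture for $T^2$ ([FrH], [Hi]). In general there is no cross-section. Moreover, if $\int\kappa\,dA\ne0$, no energy level is of contact type.

Throughout the paper, closed orbits are simple and unparametrized unless we speak of iterates. Our main result is the following.

\begin{theorem}\label{main}
Let $(V,\omega)$ be a closed connected symplectic four-manifold with $b^+=1$, and let $H$ be a smooth function on an open subset of $V$. Then for almost every $s\in\R$, every compact component of $H^{-1}(s)$ whose fundamental group is not cyclic carries infinitely many closed orbits.
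\end{theorem}

No exactness, stability or nondegeneracy is assumed. The condition on the fundamental group is needed, as irrational ellipsoids and the suspension of an irrational rotation of $S^2$ show. Zehnder's flows on $T^4$, which have no closed orbits on an interval of levels [Z], show that the condition $b^+=1$ cannot simply be dropped.

As a corollary we obtain

\begin{theorem}\label{mag}
For every metric and every function $\kappa$ on $T^2$, and for almost every $v>0$, there are infinitely many closed magnetic geodesics of speed $v$.
\end{theorem}

Indeed, the levels are three-tori. After a translation in the fibers, the symplectic form is $dp\wedge dq+c\,dq_1\wedge dq_2$ with $c$ constant. If $c=0$, bounded sets embed in a large $S^2\times S^2$. If $c\neq0$, the form equals
$$c\,d(q_1+p_2/c)\wedge d(q_2-p_1/c)-c^{-1}dp_1\wedge dp_2,$$
and bounded sets embed in $T^2\times S^2$. Both manifolds have $b^+=1$. The same argument allows a potential, at energies above its maximum.

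A second corollary extends the Conley conjecture for surfaces to energy levels without cross-sections.

\begin{theorem}\label{stab}
Let $F$ be a closed symplectic surface of positive genus and $H$ a smooth function on $F\times{\bf C}$. For almost every $s$, every compact component $Y$ of $H^{-1}(s)$ on which the symplectic form is not exact carries infinitely many closed orbits.
\end{theorem}

Here bounded sets embed in $F\times S^2$. The projection $Y\to F$ is nontrivial on $H^2$, so $\pi_1(Y)$ is not cyclic.

For magnetic flows on tori, one closed orbit on almost every level has long been known; see [G] and [GK]. For $\int\kappa\,dA=0$, Abbondandolo, Macarini, Mazzucchelli and Paternain [AMMP] found infinitely many on almost every level below the Ma\~n\'e critical value, and above that value one can minimize in each homotopy class. For $\int\kappa\,dA\ne0$ and a general metric, the results known to us concern low energies. They are due to Asselle and Benedetti [AB] when $\kappa$ changes sign, and to Ginzburg, G\"urel and Macarini [GGM] when $\kappa$ has no zeros.

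For hypersurfaces of contact type, Theorem \ref{main} follows from the work of Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu [CGHHL]. For nondegenerate Reeb flows see [CGHP] and [CDR], and for stable hypersurfaces see [CR]. The closest earlier work on arbitrary levels is that of Prasad [P]. Using curves of high degree, he found two closed orbits on almost every level in $\R^4$ and in certain other exact manifolds. He also found infinitely many when all closed orbits are hyperbolic or Moser stable, in manifolds with $b^+=1$ and rational symplectic class. We note that Theorem \ref{mag} says nothing about the exceptional speeds or about the homotopy classes of the orbits.

Our starting point is the idea of Liu and Tian [LiuT]. They assume that closed orbits are absent, and deform the Cauchy--Riemann equation along the hypersurface. A nonzero GW invariant, of any genus, keeps the moduli space nonempty, until an energy estimate shows that it is empty. We follow this scheme under the weaker assumption that there are finitely many closed orbits. As in [P], we use curves of degree $d\to\infty$. They have area $O(d)$, pass through $k\sim d^2[\omega]^2/2$ points, and have Euler characteristic about $-2k$. We deform the equation by stretching along many levels, as Fish and Hofer do in [FH2]. There are two further steps.

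First, the levels need not be stable, so the slices of a stretched curve have no a priori length bound. The nonvanishing of the invariant gives a fixed point theorem (Theorem \ref{fix}), by which the almost complex structure may be chosen {\em in terms of the curve}. We let the energy level increase where the slices are long. The energy estimate then bounds all slices at once. This plays the role of Struwe's monotonicity argument [St].

Second, a count of Euler characteristics shows that near many of the $k$ points the stretched curve is very simple. Counts of this kind, for curves in embedded contact homology, appear in [HT], [CGHP] and [CGHHL]. We use the fixed point theorem again to move each of the $k$ points to a position where the curve cannot be simple. This is the contradiction.

Section 2 sets up the main assumption. Sections 3 and 4 construct the curves and their limits. Sections 5 and 6 contain the intersection estimates and the count. The proof of Theorem \ref{main} is completed in Section 7 when some relevant orbit has irrational rotation number, and in Section 8 otherwise.

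\section{The Main Assumption}

In this section we negate the theorem, choose a good level, and put the flow into a convenient form near the closed orbits.

\begin{lemma}\label{coh}
Let $Y$ be a compact component of a regular level. Every class in $H^2(V;\R)$ restricts on $Y$ to a multiple of $[\omega|_Y]$. There is an integral symplectic form on $V$ which is a constant multiple of $\omega$ near $Y$.
\end{lemma}

\pf
Classes coming from $H_2(Y;\R)$ have square zero in $V$, and the intersection form is negative definite on $[\omega]^\perp$. So a class in $H_2(Y;\R)$ of area zero vanishes in $V$. This proves the first claim. It also lets us rescale $\omega$ so that $[\omega|_Y]$ is rational. Then there are rational classes arbitrarily near $[\omega]$ with the same restriction to $Y$. The difference is represented by a small closed form vanishing near $Y$. Add this form and clear denominators.
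\QED

Critical values have measure zero, and the compact components of regular levels are covered by countably many one-parameter families. We may therefore assume that $[\omega]$ is integral and that $H$ is the coordinate $s$ on an open set $I\times Y\subset V$, where $Y$ is closed and connected and $\pi_1(Y)$ is not cyclic. Write
$$\omega=\omega_s+ds\wedge\theta_s,\qquad \partial_s\omega_s=d\theta_s .$$
The flow on the level $s$ is directed by a field $X_s$ spanning $\ker\omega_s$, with $\theta_s(X_s)>0$. We will derive a contradiction from the following.

\head{Main Assumption (I):} For a set of $s$ of positive measure, $X_s$ has finitely many closed orbits.

\medskip

A framed closed orbit has a rotation number $\rho\in\R$, that of the linearized flow. We call the orbit {\em rational} or {\em irrational} as $\rho$ is. Irrational orbits are elliptic, and all their iterates are nondegenerate. A rational orbit, with $\rho=p/q$ in lowest terms, is either hyperbolic or {\em resonant}. The latter means that the $q$-th power of its linearized return map is unipotent.

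\begin{lemma}\label{sard}
For almost every $s_*$, each closed orbit $\gamma$ of $X_{s_*}$ has the following properties.

\noindent(i) It bounds no rational $2$-chain in $Y$ of $\omega_{s_*}$-area zero.

\noindent(ii) Suppose $\gamma$ is resonant, and let $f_s$ be the return maps to a small transverse disc. There is a smooth curve $z(s)$ in the disc, with $z(s_*)\in\gamma$, along which $f_s(z)-z$ and ${\rm tr}\,(Df_s(z))^q-2$ vanish to infinite order at $s_*$.
\end{lemma}

\pf
Countably many local families of return maps account for all closed orbits, so we consider one of them.

(i) Close the orbit segment from $z$ to $f_s(z)$ by a straight segment. For each of the countably many rational classes of spanning chains, let $a(s,z)$ be the $\omega_s$-area. At a fixed point, $\partial_za=0$ and $\partial_sa=\int_\gamma\theta_s>0$. So near the fixed points $\{a=0\}$ is a smooth surface, and they are critical points of $s$ on it. Apply Sard's theorem.

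(ii) Fix $q$, and let $K$ be the common zero set of the three functions of $(s,z)$ in question. Suppose that a point of $K$ lies on a submanifold $M$, and that one of the functions has finite order there when restricted to $M$. Then some partial derivative of the restriction has a regular zero at the point. So the point lies on one of countably many hypersurfaces of $M$. By induction on dimension, there are countably many submanifolds such that each point of $K$ lies on one along which all three functions are flat at that point. Discard the critical values of $s$ on these submanifolds. Then take $z(s)$ inside the relevant one.
\QED

\head{Choice of a level}

The set in (I) is Borel. By measurable selection and Lusin's theorem it contains a compact set $B$ of positive measure, satisfying Lemma \ref{sard}, on which the closed orbits $\gamma_1(s),\dots,\gamma_N(s)$ and their periods depend continuously on $s$. We will shrink $B$ finitely many times, keeping it compact and of positive measure.

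Restricting $B$ to a short interval, we find disjoint solid tori
$$U_i=\{(t,z)\in\R/\Z\times{\bf C}: |z|<1\},\qquad U_i'=\{|z|<1/2\},$$
called {\em tubes}. In them $dt(X_s)>0$, the form $\omega_s$ is positive on the discs, and $\gamma_i(s)\subset U_i'$ is a graph over $t$. Rotation numbers are measured in these coordinates, per unit of $t$. We arrange that the type of $\gamma_i(s)$ is constant on $B$, and that in the rational case $\rho_i=p_i/q_i$ is constant. In that case $\rho_i(s)$ always denotes this constant.

An irrational orbit belongs to a smooth family with smooth rotation number $\rho_i(s)$. We arrange that $\rho_i'>0$, $\rho_i'=0$ or $\rho_i'<0$ on all of $B$, and call $i$ {\em increasing}, {\em flat} or {\em decreasing} accordingly. Almost every number is Diophantine, so for decreasing $i$ we may assume
\begin{equation}\label{dio}
|m\rho_i(s)-w|\ge c\,m^{-11/10}\qquad(s\in B,\ m\ge1,\ w\in\Z).
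\end{equation}

Let $\varpi\in H_1(Y;\R)$ be Poincar\'e dual to $[\omega_s]$. Consider the vectors $u\ge0$ with $\sum u_i[\gamma_i]\in\R\varpi$, and fix one of maximal support. We call $i$ {\em essential} if $u_i>0$. Sums over $i$ will always run over essential indices.

Let $\vartheta=\arg z/2\pi$. Identify $H_i=H_1(\partial U_i';\R)$ with $\R^2$ by $m_i=\int dt$ and $w_i=\int d\vartheta$. Let $\Lambda\subset\bigoplus H_i$ be the kernel of the map to the first homology of the complement of the essential $U_i'$. By Poincar\'e duality, $\Lambda$ is a rational Lagrangian subspace. Put
$$b_i^s=\rho_i(s)m_i-w_i .$$
Then
\begin{equation}\label{lag}
\sum_i m_i(v)\,b_i^s(v')=\sum_i b_i^s(v)\,m_i(v')\qquad(v,v'\in\Lambda).
\end{equation}
Let $K_s=\{m(v):v\in\Lambda,\ b^s(v)=0\}$, and let $S$ be the largest support of a nonnegative vector in $K_s$. We shrink $B$ so that $S$ does not depend on $s\in B$.

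Finally, translate $s$ so that $0\in B$ is a point of density of $B$. For flat $i$, all derivatives of $\rho_i$ then vanish at $0$. Since $\Lambda$ is Lagrangian, $b^0(\Lambda)=K_0^\perp$. By the theorem of the alternative for linear inequalities, there is $v^0\in\Lambda$ with
\begin{equation}\label{farkas}
b_i^0(v^0)\ge0\ \mbox{ for all }i,\qquad b_i^0(v^0)>0\ \mbox{ for }i\notin S.
\end{equation}

Choose a $1$-form $\lambda$ on $Y$ which equals $dt$ in all tubes and is positive on $X_s$ for small $s$. Normalize $\lambda(X_s)=1$, so that $X_s=\partial_t+\Xi_s(t,z)$ in the tubes. After an $s$-dependent isotopy preserving $t$, we have $\gamma_i:=\gamma_i(0)=\{z=0\}$ and the following. For irrational or hyperbolic $i$, $\Xi_s(t,0)=0$ for all small $s$. For resonant $i$, by Lemma \ref{sard}, both $\Xi_s(t,0)$ and ${\rm tr}\,A_s^{q_i}-2$ are flat at $s=0$. Here $A_s$ is the monodromy of $D\Xi_s(t,0)$.

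\head{The large parameter}

From now on $d$ is a large integer. The constants $c,C>0$ and the symbols $O$, $o$ refer to $d\to\infty$. They do not depend on any choice made after $d$. Set
$$h=d^{-1/2},\qquad L=C_1d^{3/2},$$
where $C_1$ will be fixed in Proposition \ref{flux}. Thus $Lh=O(d)$.

For flat $i$, the interval $\rho_i([0,h])$ has length $O(d^{-\infty})$. So it contains at most one fraction of denominator $\le2L$. Hence there is a compact set $B_d\subset B\cap[0,h]$ of measure at least $2^{-N-1}h$ with the following property:
\begin{equation}\label{farey}
\begin{array}{c}
\mbox{for flat $i$, no fraction of denominator $\le2L$}\\
\mbox{lies in the convex hull of $\rho_i(B_d)$.}
\end{array}
\end{equation}

Resonant orbits need not form smooth families. The next lemma repairs this.

\begin{lemma}\label{pert}
There is a function $G(s,t,z)$, supported in the essential resonant tubes and with all derivatives $O(d^{-\infty})$, such that the following hold for the form $\omega+d(G\,dt)$.

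\noindent(i) Each essential $\gamma_i$ is a closed orbit for all $s\in[0,h]$.

\noindent(ii) For $s\in B_d$, each closed orbit of period $\le3L$ lies within $o(1)$ of some $\gamma_i$. It equals $\gamma_i$ if $i$ is irrational or hyperbolic.

\noindent(iii) If $i$ is essential and resonant, such an orbit has period dividing $q_i$ and rotation number $\rho_i+O(d^{-4})$. Two distinct points of such orbits in one disc turn $p_i$ times around each other in time $q_i$.

Given finitely many levels in $B_d$, an arbitrarily small change of $G$ keeps (i), keeps (ii) and (iii) on these levels, and makes all iterates of these orbits in essential tubes nondegenerate on these levels.
\end{lemma}

\pf
Take the function linear in $z$ whose Hamiltonian field cancels $\Xi_s(t,0)$ at $z=0$. Cut it off outside $|s|\le2h$, $|z|\le d^{-20}$. By flatness all its derivatives are $O(d^{-\infty})$, and (i) holds.

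Let $g$ be the $q_i$-th power of the new return map. The matrix $Dg(0)$ is bounded, and has determinant $1$ and trace $2+O(d^{-\infty})$. So it is within $O(d^{-\infty})$ of a unipotent matrix. Rescaling one coordinate, we get a norm with $|z|\le\|z\|\le Cd^4|z|$ and $\|Dg(0)-1\|\le d^{-4}$. On the ball $\|z\|\le d^{-10}$ we then have $\|Dg-1\|\le2d^{-4}$.

An orbit meeting the support of $G$ stays in this ball for $3L$ iterates of $g$. Its successive displacements $\delta_l=g^{l+1}z-g^lz$ satisfy $\|\delta_l-\delta_0\|\le\|\delta_0\|/2$. If it closes up, then $\delta_0=0$, and the eigenvalues of $Dg$ there are within $2d^{-4}$ of $1$. Every other closed orbit is one of the original $\gamma_i(s)$.

For $d$ large, the rotation number over time $q_i$ is close to $p_i$. So is the relative winding of two fixed points of $g$, since their difference solves a linear equation close to the linearization along $\gamma_i$. This winding is an integer. This proves (ii) and (iii).

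For the last claim, first make $\gamma_i$ and its iterates nondegenerate by adding a term quadratic in $z$. Then perturb away from $\gamma_i$, as in [R]. The new orbits of period $\le3L$ are close to iterates of old ones. The displacement argument, centered at the old orbit, applies to them.
\QED

We keep the notation $\omega,\omega_s,\theta_s,X_s,\Xi_s$ for the perturbed objects. Thus we work from now on under

\head{Main Assumption (II):} For each large $d$, the flow has properties (i)--(iii) of Lemma \ref{pert}.

\section{Moduli Space of Holomorphic Cycles}

In this section we define a family of almost complex structures and the corresponding moduli space. We then deduce a fixed point theorem from the GW invariant.

\subsection{Necks}

Choose levels $s_0<\dots<s_n$ in $B_d$ with $s_\nu-s_{\nu-1}\ge ch/n$, for instance the quantiles of Lebesgue measure on $B_d$. Let $\psi\ge0$ be a bump function on $[-1,1]$ of integral one, with primitive $\Psi$ vanishing at $-1$. Given a large $R$ and positions $4\le a_1\le\dots\le a_n\le R-4$, put
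$$\sigma(r)=s_0+\sum_\nu(s_\nu-s_{\nu-1})\Psi(r-a_\nu),\qquad r\in[0,R].$$
Fix a small $\epsilon>0$, independent of $d$. Extend $\sigma$ to a smooth map of $[-2,R+2]$ onto $[-2\epsilon,2\epsilon]$ with $0\le\sigma'\le C\epsilon$, and with $\sigma'=\epsilon$ on the first and last unit intervals.

Replace $[-2\epsilon,2\epsilon]\times Y\subset V$ by the {\em neck} $[-2,R+2]\times Y$. We call its coordinate $r$ the {\em height}. The pull-back of $\omega$ by $\sigma$ is the closed form
$$\Omega=\omega_{\sigma(r)}+\sigma'(r)\,dr\wedge\theta_{\sigma(r)} .$$
Fix a complex structure on $\xi=\ker\lambda$ which is positive for $\omega_0$ and is multiplication by $\sqrt{-1}$ in the tubes. Extend it to $J$ on the neck by $J\partial_r=X_{\sigma(r)}$, and to a fixed $\omega$-tame structure outside the neck.

Let $\zeta=\zeta_1\partial_r+\zeta_2X_\sigma+\zeta'$ with $\zeta'\in\xi$. The mixed terms in $\Omega(\zeta,J\zeta)$ are $O(\sigma'(|\zeta_1|+|\zeta_2|)|\zeta'|)$. Since $\sigma'$ is small,
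\begin{equation}\label{pos}
\Omega(\zeta,J\zeta)\ge c\big(|\zeta'|^2+\sigma'(\zeta_1^2+\zeta_2^2)\big),\qquad
dr\wedge\lambda(\zeta,J\zeta)=\zeta_1^2+\zeta_2^2 .
\end{equation}
Now replace $\sigma$ in the definition of $\Omega$ by $(1-\delta)\sigma+\delta\sigma_1$, where $\sigma_1$ is a diffeomorphism equal to $\sigma$ near the ends. This adds mixed terms of size $O(\delta)$. So for small $\delta$ it gives a symplectic form which tames $J$ and is isomorphic to $\omega$.

In a tube, the projection to the $(r,t)$-cylinder is holomorphic, and a graph $z(r,t)$ is holomorphic if and only if
\begin{equation}\label{floer}
\partial_rz+\sqrt{-1}\,\big(\partial_tz-\Xi_{\sigma(r)}(t,z)\big)=0 .
\end{equation}
In particular, for essential $i$ the cylinder $Z_i$ over $\gamma_i$ is holomorphic on $[0,R]$.

\subsection{Cycles}

A {\em cycle} is a finite sum ${\cal C}=\sum e_PP$ of distinct irreducible simple $J$-holomorphic curves, with positive integer multiplicities. For an interval $I$ of heights we put
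$$E(I)=\int_{{\cal C}\cap(I\times Y)}\Omega,\qquad \phi(r)=\int_{{\cal C}\cap(\{r\}\times Y)}\lambda\ \ge0 .$$
By (\ref{pos}), the Riemannian area over $I$ is at most $C(E(I)+\int_I\phi)$. Stokes' theorem for $d\lambda$ and Gronwall's inequality then give the following bound, which is that of [FH1]. For regular heights $r,r'$ bounding $I$,
\begin{equation}\label{gron}
\phi(r')\le e^{C|r'-r|}\big(\phi(r)+CE(I)\big).
\end{equation}

Let $A$ be Poincar\'e dual to $d[\omega]$. A cycle of class $A$ has total energy $d[\omega]^2$. Since $\sigma'=\epsilon$ near the ends of the neck, (\ref{pos}) and (\ref{gron}) show that
\begin{equation}\label{ends}
\mbox{$\phi$ and the area are $O(d)$ over $[-2,5]\cup[R-5,R+2]$.}
\end{equation}

For a class $A'$ put $k(A')=(A'\cdot A'+c_1(A'))/2$. Let $g_P$ be the genus of the domain of $P$.

\begin{lemma}\label{dim}
For $d$ large, every cycle of class $A$ has connected support, and
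$$\sum_P(c_1(P)+g_P-1)\le k(A).$$
Equality holds only for a connected embedded curve of multiplicity one.
\end{lemma}

\pf
If the support were disconnected, we would have $A=A'+A''$ with $A'\cdot A''=0$. Then $A'\cdot A'=d\,\omega(A')>0$, and likewise for $A''$. This contradicts $b^+=1$.

By the adjunction formula, $c_1(P)+g_P-1\le k(P)$, with equality only for embedded $P$. Put $A'=\sum(e_P-1)[P]$. Then $\sum k(P)$ equals $k(A-A')$ minus the sum of the intersection numbers of distinct components. This settles the case where all $e_P=1$. Otherwise $e=\omega(A')$ lies in $[1,d[\omega]^2]$. Since $b^+=1$, we have $(A'-c_1/2)^2\le(e+C)^2/[\omega]^2$. Therefore
$$k(A-A')-k(A)=-de+\tfrac12\big(A'\cdot A'-c_1(A')\big)\le-de/2+Ce<0 .$$
\QED

\subsection{Transversality and a fixed point theorem}

The Betti number $b_1=b_1(V)$ is even. Put $k=k(A)-b_1/2$, and fix disjoint loops in $V$ forming a basis of $H_1(V;\Z)$ modulo torsion. We use the following fact.

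\head{Nonvanishing of the invariant.} For $d$ large and generic data, the number of connected embedded curves of class $A$ passing through $k$ given points and meeting the $b_1$ loops is odd.

\medskip

This is Taubes' theorem [T], in the form for $b^+=1$ given in [LL1], combined with the wall crossing formula [LL2]. The Seiberg--Witten invariant of $A$ with these loops inserted changes by $\pm1$ across the wall. It vanishes in the other chamber, because $\omega(-c_1-A)<0$. By Lemma \ref{dim}, only connected embedded curves contribute.

Let $\Pi$ be a compact convex body. Let $J_\pi$ and the distinct points $x_1(\pi),\dots,x_k(\pi)$, lying off the loops, depend smoothly on $\pi\in\Pi$. Assume that each $J_\pi$ is tamed by a form isomorphic to $\omega$, as above. Let ${\cal M}$ be the space of pairs $(\pi,{\cal C})$, where ${\cal C}$ is a $J_\pi$-cycle of class $A$ which meets all the points and loops. We use the topology of currents. By Gromov compactness ${\cal M}$ is compact and metrizable, and the supports vary continuously in the Hausdorff sense.

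\begin{theorem}\label{fix}
For every continuous map $\Phi:{\cal M}\to\Pi$ there is $(\pi,{\cal C})\in{\cal M}$ with $\Phi(\pi,{\cal C})=\pi$. Moreover, ${\cal C}$ can be taken to be a limit of connected embedded curves of class $A$, holomorphic for structures converging to $J_\pi$.
\end{theorem}

\pf
By the Stone--Weierstrass theorem, $\Phi$ is uniformly approximated by a smooth function $\Phi'$ of $\pi$ and of the integrals of finitely many $2$-forms over ${\cal C}$. We can take its values in a compact convex subset of the interior of $\Pi$.

Make a small generic perturbation of the family of structures and constraints. By the standard transversality theorem for simple curves [MS], the cycles of each combinatorial type, with marked points at the constraints, form a manifold. Its dimension is
$$\dim\Pi+2\sum_P(c_1(P)+g_P-1)-2k(A).$$
By Lemma \ref{dim}, this equals $\dim\Pi$ for the top stratum of connected embedded curves. It is at most $\dim\Pi-2$ for every other type.

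Fix an interior point $\pi_0$, and consider the equation
$$\pi=\tau\Phi'(\pi,{\cal C})+(1-\tau)\pi_0+y,\qquad\tau\in[0,1].$$
For a generic small vector $y$ it is transverse on every stratum, and also at $\tau=0,1$. So it has solutions only in the top stratum, and none over $\partial\Pi$. The solutions form a compact one-manifold. It has an odd number of boundary points at $\tau=0$, so there is a solution at $\tau=1$. Let $y$, the perturbation and the error in $\Phi'$ tend to zero, and apply Gromov compactness.
\QED

\section{Compactness}

We now choose the positions $a_\nu$ in terms of the cycle, and let $R\to\infty$.

Put $F(r)=\int\psi(r'-r)\phi(r')\,dr'$. It depends continuously on the cycle. Let $a_\nu({\cal C})$ be the quantile of order $\nu/(n+1)$ of the positive density
$$\max(F-L,0)+\frac1{4nR}\qquad\mbox{on }[4,R-4].$$
We call a cycle {\em balanced} if $a_\nu({\cal C})=a_\nu$ for all $\nu$.

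\begin{pro}\label{flux}
For a suitable constant $C_1$ and each large $d$, there is an $n$, independent of $R$, such that every balanced cycle of class $A$ satisfies $F<2L$ on $[0,R]$.
\end{pro}

\pf
We first claim that there is $\hbar>0$, depending only on $d$, with the following property. Suppose that $F(r)\le2L$, and that both the energy and the variation of $\sigma$ on $[r-2,r+2]\subset[0,R]$ are less than $\hbar$. Then over $[r-\frac32,r+\frac32]$ the cycle lies in the union of the $N$ tubes $U_i'$.

Note that $\sigma(r)$ is then within $\hbar$ of $B_d$. If the claim failed for a sequence $\hbar\to0$, then (\ref{gron}) and compactness for holomorphic currents of bounded mass [T] would give a limit of energy zero, for a constant $\sigma\in B_d$. By (\ref{pos}) the limit is tangent to the span of $\partial_r$ and $X_\sigma$. So it is a sum of cylinders over closed orbits of period $\le2L$. This contradicts Lemma \ref{pert}(ii). The same argument shows that $\hbar$ can be chosen to work for all sufficiently small changes of $G$.

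At a height $r$ as in the claim, $F'(r)=0$, because $d\lambda=0$ in the tubes. The remaining heights with $F\le2L$ have measure $O(d/\hbar)$, and $|F'|\le CL$ at them by (\ref{gron}). So the total variation of $\min(F,2L)$ is bounded by a number $K(d)$, independent of $n$ and $R$. Choose $n\ge4K(d)/L+2$.

Suppose that $F$ reaches $2L$. By (\ref{ends}), $F<L$ outside $[4,R-4]$. So the bound on $F'$ gives $\int\max(F-L,0)\ge cL\ge1$. Hence between any two consecutive $a_\nu$ there is a point with $F>L$. The bound on the variation now shows that $F(a_\nu)\ge L/2$ for at least $n/2$ values of $\nu$. By (\ref{pos}),
$$d[\omega]^2\ \ge\ c\int\sigma'\phi\ \ge\ c\sum_\nu(s_\nu-s_{\nu-1})F(a_\nu)\ \ge\ c'hL=c'C_1d .
\eqno(\mbox{\it Main Estimate})$$
The constant $c'$ does not depend on $C_1$. So this is false for $C_1$ large.
\QED

Fix this $n$ and the levels $s_\nu$. Then use the last part of Lemma \ref{pert} on these levels.

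Write $R=(2k+1)R'$. For $j=1,\dots,k$ define the {\em window} $W_j=[(2j-1)R',2jR']$, with midpoint $r_j$. The $j$-th point constraint will always be at height $r_j$.

Suppose that for a sequence $R\to\infty$ we are given balanced cycles ${\cal C}_R$ provided by Theorem \ref{fix}. Choose connected embedded curves $\Sigma_R$ so close to them that the two sequences have the same limits in what follows. By adjunction,
\begin{equation}\label{genus}
-\chi(\Sigma_R)=A\cdot A-c_1(A)=2k+O(d).
\end{equation}

\head{Two tools}

The first is Fish's compactness theorem [F]. Consider compact holomorphic curves in a compact manifold with boundary, for converging almost complex structures. Suppose that their boundaries lie in the boundary, and that their areas and genera are bounded. Then a subsequence converges in Gromov's sense once a thin collar of the boundary is removed.

The second is the asymptotic analysis of [HWZ] and [Si]. Let $\sigma$ be constant. Let $z,z'$ be distinct solutions of (\ref{floer}), of period $m$ in $t$, converging as $r\to+\infty$ to the same nondegenerate orbit of rotation number $\rho$. Then
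\begin{equation}\label{asym}
z-z'=e^{\mu r}(\eta(t)+o(1)),
\end{equation}
where $\eta$ is an eigenfunction of $-\sqrt{-1}(\partial_t-D\Xi)$ with eigenvalue $\mu<0$. The winding number of an eigenfunction is monotone in the eigenvalue. The eigenfunctions of a given winding number span a plane, whose nonzero elements have no zeros. For $\mu<0$ the winding number is at most $m\rho$. At $-\infty$ the inequalities are reversed.

\begin{pro}\label{floors}
After passing to a subsequence, there are heights $0=h_0<h_1<\dots<h_l=R$, whose differences tend to infinity, with the following properties.

\noindent(i) Each $a_\nu$ and each $r_j$ is at a bounded distance from some $h_\alpha$.

\noindent(ii) After translation by $-h_\alpha$, the functions $\sigma$ converge, and the cycles converge to a cycle, called {\em floor} $\alpha$. Its components have finite genus and finitely many ends. Each end is a graph $z(r,t)$, $t\in\R/m\Z$, converging to a closed orbit in an essential tube, on one of the levels $s_\nu$.

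\noindent(iii) For some $T$, at heights more than $T$ away from all $h_\alpha$ the cycle ${\cal C}_R$ lies in the essential tubes $U_i'$, with total degree less than $2L$.
\end{pro}

\pf
On each level $s_\nu$ there are finitely many closed orbits of period $\le2L$. Choose disjoint thin tubular neighborhoods of them. The claim in the previous proof holds for these neighborhoods, with a smaller $\hbar$, wherever $\sigma$ is constant. The number of disjoint intervals of energy $\ge\hbar$ is bounded independently of $R$. Group these intervals, the $a_\nu$, the $r_j$ and the two ends of the neck into clusters of bounded diameter. This defines the $h_\alpha$.

Away from the clusters, the cycle is a branched cover of the $(r,t)$-cylinder inside the thin neighborhoods. Its degrees $m_i\ge0$ in the $N$ tubes represent the class of a slice, which is $\pm d\varpi$. So only essential tubes occur. This proves (i) and (iii).

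The area over unit intervals is bounded, by Proposition \ref{flux}. Fish's theorem, applied to $\Sigma_R$, gives the limits and bounds their genus. A branched cover of a half-cylinder with finite degree and finite genus has finitely many branch points. So the ends are graphs. They have finite energy, and hence converge to orbits.
\QED

For an end of degree $m$ in $U_i$, not contained in $Z_i$, let $w$ be its winding number around $z=0$. If it lies on the level $s$, then
\begin{equation}\label{wind}
w\le m\rho_i(s)\ \mbox{ at a positive end},\qquad w\ge m\rho_i(s)\ \mbox{ at a negative end}.
\end{equation}
The same inequalities hold for the winding number of the difference of two distinct ends in $U_i$, over a common period $m\le4L^2$. Indeed, if the limits are the same, this follows from (\ref{asym}). In the resonant case the error $O(md^{-4})$ is less than $1/q_i$, and so can be dropped. If the limits differ, equality holds by Lemma \ref{pert}(iii).

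We call $|w-m\rho_i(s)|$ the {\em defect} of the end. It is positive if $i$ is irrational.

\section{Intersection Numbers}

The floors $1,\dots,l-1$ are called {\em interior}. From now on a {\em curve} $P$ means an irreducible component of an interior floor, other than the $Z_i$. It has a multiplicity $e_P$ and an energy $E(P)$. We write $s_-\le s_+$ for the values of $\sigma$ at the two ends of its floor, and $\Delta\rho_i=\rho_i(s_+)-\rho_i(s_-)$. Let $m_i^\pm$ be the total degrees of the positive and negative ends of $P$ in $U_i$.

Choose a cut-off function $\chi_0(|z|)$, equal to $1$ near $\overline{U_i'}$ and supported in $U_i$. Then $\Theta_i=-d\chi_0\wedge d\vartheta$ is a Thom form of $\gamma_i$. The curve $P$ defines an integral vector $v(P)\in\Lambda$ by
$$m_i=m_i^+-m_i^-,\qquad w_i=-\int_P\Theta_i .$$
Put
$$\beta_i(P)=\rho_i(s_+)m_i^+-\rho_i(s_-)m_i^--w_i .$$
Stokes' theorem for $\chi_0\,d\vartheta$, together with (\ref{wind}), gives
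\begin{equation}\label{beta}
\beta_i(P)=P\cdot Z_i+(\mbox{sum of the defects of the ends of $P$ in $U_i$})\ \ge0 .
\end{equation}
We also have
\begin{equation}\label{bbeta}
b_i^{s_\pm}(v(P))=\beta_i(P)-m_i^\mp\Delta\rho_i .
\end{equation}
Let $m_i(\alpha)$ be the degree of the cycle in $U_i$ between floors $\alpha$ and $\alpha+1$.

\begin{pro}\label{link}
We have $\sum_Pe_P\beta_i(P)=O(d)$ for every essential $i$. If $i\notin S$, then $m_i(\alpha)=O(d)$ for all $\alpha$.
\end{pro}

\pf
By (\ref{ends}), we can cut floor $0$ at a height in $[1,2]$, and floor $l$ at a height in $[R-2,R-1]$, along slices of length $O(d)$. Discard the outer parts. Let $I_i(\alpha)$ be the integral of $\Theta_i$ over the floors $0,\dots,\alpha$. For $\alpha<l$ put
$$B_i(\alpha)=I_i(\alpha)+\rho_i(s)\,m_i(\alpha),$$
where $s$ is the level above floor $\alpha$. Copies of $Z_i$ contribute $O(Lh)=O(d)$ in total to the changes of $B_i$. So
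\begin{equation}\label{tele}
B_i(\alpha)-B_i(0)=\sum_{P\ {\rm in\ floors}\ 1,\dots,\alpha}e_P\beta_i(P)+O(d).
\end{equation}

\noindent Step I. We show that $B_i(0)\ge-Cd$.

The winding of the slice around $Z_i$ is not controlled by its length, so we average over nearby cylinders. The equation (\ref{floer}) on floor $0$, for $r\ge0$, has the solution $z=0$. As $d\to\infty$ it converges uniformly, with all derivatives, to a fixed equation independent of $r$.

Take $\mu<0$ outside the spectrum of the corresponding operator along $\gamma_i$. Let ${\cal E}$ be the plane spanned by the eigenfunctions of one winding number, both of whose eigenvalues are below $\mu$. On functions decaying like $e^{\mu r}$, the linearized equation is uniquely solvable once the spectral projection of $z(0,\cdot)$ below $\mu$ is prescribed. The implicit function theorem gives decaying solutions $z_\eta$, with $|z_\eta|<1/8$, for $\eta$ in a disc in ${\cal E}$ whose size is independent of $d$. Nonzero elements of ${\cal E}$ have no zeros. So for a small disc the maps $\eta\mapsto z_\eta(r,t)$, $r\in[1,2]$, are uniformly bi-Lipschitz.

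Let $\vartheta_\eta$ be an angle function around the graph of $z_\eta$, equal to $\arg(z-z_\eta)/2\pi$ for $|z|\le1/4$ and to $\vartheta$ for $|z|\ge1/2$. For almost every $\eta$, the graph meets floor $0$ in finitely many points, all positive. By Stokes' theorem and (\ref{wind}),
$$0\le B_i(0)-\int_{\rm slice}\chi_0\,d\vartheta_\eta .$$
We have $|d\vartheta_\eta|\le C/|z-z_\eta|$, and the average of this over $\eta$ is bounded. So the average of the last integral is $O(d)$, as required.

The same argument on floor $l$ gives $B_i(l-1)\le I_i(l)+Cd$.

\medskip
\noindent Step II. By the choice of $u$, the form $\sum u_i\Theta_i$ differs from a fixed multiple of $\Omega$ by the differential of a bounded $1$-form on the neck. Hence $\sum u_iI_i(l)=O(d)$. By Step I, $\sum u_iB_i(l-1)\le Cd$. By Step I and (\ref{tele}), $B_i(\alpha)\ge-Cd$ for all $i$ and $\alpha$. All $u_i$ are positive, so (\ref{tele}) gives the first claim, and also $B_i(\alpha)=O(d)$.

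\medskip
\noindent Step III. Take $v^0$ from (\ref{farkas}). The form $\sum m_i(v^0)\Theta_i$ is exact. Let $y_i$ be the period of a primitive along $\gamma_i$. By Stokes' theorem and (\ref{lag}), for all $v\in\Lambda$,
$$\sum y_im_i(v)=-\sum m_i(v^0)w_i(v)=-\sum w_i(v^0)m_i(v).$$
The vectors $m(v)$ are all the relations among the essential $[\gamma_i]$. So, after adding a closed form to the primitive, we have $y_i=-w_i(v^0)$. Stokes' theorem on the floors $0,\dots,\alpha$ now gives
$$\sum_im_i(v^0)B_i(\alpha)=\sum_ib_i^0(v^0)\,m_i(\alpha)+O(d).$$
The left side is $O(d)$, and (\ref{farkas}) gives the second claim.
\QED

\head{Partners}

We need some linear algebra, for $Y$ and for one finite cover $Y'\to Y$ which will be chosen in Section 7. The tubes of $Y'$ are the components of the preimages of the essential tubes. We define $H_i$, $m_i$, $w_i$, $\Lambda$ and $b_i^s$ for $Y'$ by the same formulas, using the pull-backs of $dt$ and $d\vartheta$. The only change is that the intersection form $m_iw_i'-w_im_i'$ is divided by the covering degree of the tube.

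\begin{definition}
Two irrational tubes $i\ne j$ are {\em partners} if $\Lambda\cap(H_i\oplus H_j)$ is the graph of an isomorphism $H_i\to H_j$ taking $\ker b_i^0$ to $\ker b_j^0$.
\end{definition}

A tube has at most one partner. Otherwise two such graphs would pair only through $H_i$, and $\Lambda$ would not be isotropic.

\begin{lemma}\label{alg}
There is $\epsilon_1>0$ such that the following hold, in $Y$ and in $Y'$, for $s$ near $0$ and all integral $v\in\Lambda$ with $\max_i|b_i^s(v)|<\epsilon_1$.

\noindent(i) The number of irrational $i$ with $v_i\ne0$ is not one.

\noindent(ii) If $v$ is supported on exactly two tubes, both irrational, then they are partners.
\end{lemma}

\pf
For rational $j$, the number $b_j^s(v)$ lies in $\Z/q_j$, so it vanishes when $\epsilon_1$ is small.

(i) Fix an irrational $i$. Consider the $v\in\Lambda$ with $b_j(v)=0$ for rational $j$ and $v_j=0$ for irrational $j\neq i$. They form a rational subspace. Its projection to $H_i$ is isotropic, so it lies in a rational line. Since $\rho_i(0)$ is irrational, $|b_i^s|$ is bounded below on the nonzero integral points of that line, uniformly for $s$ near $0$.

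(ii) The space $\Lambda\cap(H_i\oplus H_j)$ is rational and isotropic, so it has dimension at most two. If one of its projections is not onto, we argue as in (i). Otherwise it is the graph of an isomorphism. If the tubes are not partners, $b^0$ is injective on this graph. So $b^s$ is bounded below on its nonzero integral points.
\QED

\section{Curves of Small Energy}

Fix a small $\epsilon_0>0$, independent of $d$, with $\epsilon_0\deg(Y'/Y)<\min(\epsilon_1,1)$. It will be decreased once more in the next proof.

\begin{definition}
A curve $P$ is {\em low} if $E(P)+\sum_i(\beta_i(P)+m_i^-|\Delta\rho_i|)<\epsilon_0$.
\end{definition}

By Proposition \ref{link} and the bound $Lh=O(d)$,
\begin{equation}\label{few}
\sum_{P\ {\rm not\ low}}e_P=O(d).
\end{equation}
A low curve is disjoint from all $Z_i$, by (\ref{beta}). Lemma \ref{alg} applies to it, by (\ref{bbeta}). It has at least one end, since a closed curve has positive integral energy.

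Call an essential irrational index {\em good} unless it is decreasing and belongs to $S$. An end or a circle is called good if it lies in a good tube.

\begin{lemma}\label{low}
Let $P$ be a low curve.

\noindent(i) $P$ is not a plane.

\noindent(ii) If $P$ has an end in an irrational tube, then it has at least two good ends.
\end{lemma}

\pf
We begin with (ii). By Lemma \ref{alg}(i), $P$ has at least two ends in irrational tubes. So we may assume that it has an end in $U_j$, with $j\in S$ decreasing. By (\ref{beta}) and (\ref{bbeta}), $b_j^{s_\pm}(v(P))>0$.

Apply (\ref{lag}) at the level $s_\pm$ to $v(P)$ and a nonnegative vector of $K_{s_\pm}$ with support $S$. We find $i\in S$ with $b_i^{s_\pm}(v(P))<0$. By (\ref{bbeta}), $m_i^\mp>0$ and $\Delta\rho_i>0$. Such an $i$ is irrational and not decreasing, so it is good. Thus $P$ has a good negative end and a good positive end.

(i) Suppose $P$ is a plane. By (ii) its end lies in a rational tube $U_i$, and $b_j(v(P))=0$ for all $j$. Consider the classes in $H_2(Y,\gamma_i;{\bf Q})$ which satisfy these equations. Two of them with the same boundary differ by a closed class which has zero intersection with all essential orbits. By the proof of Proposition \ref{floors}, $\varpi$ is a combination of the essential orbits. So that closed class has area zero.

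Hence the unperturbed $\omega_0$-area of these classes is a fixed multiple $c_im_i$ of the boundary degree. By Lemma \ref{sard}(i), $c_i\ne0$. The limit of the end is $C^1$-close to a cover of $\gamma_i$, so
$$E(P)\ge|m_i|\,(|c_i|-o(1)).$$
We take $\epsilon_0$ smaller than all the numbers $|c_i|/2$.
\QED

\head{Pieces}

Take $T$ in Proposition \ref{floors} so large that beyond distance $T-1$ from $h_\alpha$ all ends are graphs with their limiting winding numbers. For a suitable such $T$, Fish's theorem applies to the part of $\Sigma_R$ over $[h_\alpha-T,h_\alpha+T]$. For interior $\alpha$, we call the connected components of this part {\em pieces}.

Each piece converges to a connected nodal curve, whose nonconstant components cover components of the floor. The total degree over $P$, summed over all pieces, is $e_P$. The boundary circles of a piece converge to covers of the circles cut out by the ends.

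A piece is {\em trivial} if it covers only some $Z_i$, and {\em low} if it covers only low curves. Since low curves miss the $Z_i$, every other piece covers a curve which is not low. By (\ref{few}) there are $O(d)$ such pieces.

The {\em cost} of a low piece is minus its Euler characteristic plus the number of its good boundary circles. By Lemma \ref{low}, the cost is nonnegative. If the piece has a boundary circle in an irrational tube, its cost is at least $2$. Equality then holds only if the piece is an annulus, converging to an unbranched cover of a cylinder $P$ with two good ends.

\begin{pro}\label{cost}
For $R$ large, the total cost of the low pieces is at most $2k+o(d^2)$.
\end{pro}

\pf
Let $\Sigma$ be the part of $\Sigma_R$ between the heights $h_1-T$ and $h_{l-1}+T$. It has at most $4L$ boundary circles, and $\Sigma_R$ is connected. So $-\chi(\Sigma)\le2k+O(L)$, by (\ref{genus}).

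Remove the low pieces from $\Sigma$, and call the remaining components {\em connectors}. A connector with $\ell$ boundary circles has $-\chi\ge\ell-2$. All but $O(L)$ connectors miss $\partial\Sigma$ and contain only trivial pieces. Call these {\em pure}. A pure connector lies in one tube. The total degrees of its top and bottom circles agree, so it has $-\chi\ge0$.

Adding Euler characteristics, the total cost is at most $2k+O(L)$ plus twice the number of pure connectors in good tubes. It remains to show that this number is $o(d^2)$.

Consider a pure connector in a good tube $U_i$. Each of its boundary circles has a degree $m$, a winding number $w$ and a level $s$. Its bottom circles come from positive ends of low curves, so $w<m\rho_i(s)$ for them. For its top circles $w>m\rho_i(s)$. Put
$$\iota=\sum_{\rm top}w-\sum_{\rm bottom}w\in\Z,\qquad
\Delta=\sum_{\rm top}m\rho_i(s)-\sum_{\rm bottom}m\rho_i(s).$$
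The sum of the defects of its circles is $\delta=\iota-\Delta>0$. Also, $\Delta$ is the sum over floors of $\Delta\rho_i$ times the degree of the connector in that floor. Summing over connectors, we have
$$\sum\delta=O(d),\qquad\sum|\Delta|\le Ch\max_\alpha m_i(\alpha)=O(d).$$
So only $O(d)$ connectors have $\iota\neq0$. Those with $\iota=0$ fall into three cases.

If $i$ is increasing, then $\Delta\ge0$, so there are none.

If $i$ is flat, then by (\ref{farey}) the inequalities for $w$ remain true with $\rho_i(s_0)$ in place of $\rho_i(s)$. Summing them gives $\iota>0$. So again there are none.

If $i$ is decreasing, then $i\notin S$, and $m_i(\alpha)=O(d)$ by Proposition \ref{link}. Thus $\sum|\Delta|=O(d^{1/2})$. On the other hand $|\Delta|=\delta\ge cd^{-11/10}$ by (\ref{dio}). So there are $O(d^{8/5})$ of them.
\QED

\section{GW Invariants and Closed Orbits}

In this section we prove Theorem \ref{main} when some essential orbit is irrational.

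\begin{lemma}
There is a connected finite cover $Y'\to Y$ with two distinct tubes $a$ and $b$, such that $a$ is irrational and $b$ is not a partner of $a$.
\end{lemma}

\pf
The group $\pi_1(Y)$ is residually finite, by [He] and geometrization. A finitely generated residually finite group whose finite quotients are all cyclic is abelian, and then cyclic. So $\pi_1(Y)$ has a finite quotient which is not cyclic. In the corresponding regular cover, an essential irrational orbit has at least two preimages. Let $a$ be one of them.

If $Y'$ has at least three tubes, we are done, since $a$ has at most one partner. Otherwise it has exactly two. They are exchanged by a deck transformation, which preserves the coordinates $(m,w)$ and the space $\Lambda$. If they were partners, $\Lambda$ would be the graph of a rational matrix $M$. We would have $M^2=1$ by symmetry, and $\det M=-1$ by isotropy. Such a matrix preserves only two lines, both rational. But it must preserve the irrational line $\ker b_a^0$.
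\QED

Fix this cover, and a smooth path $x:[0,1]\to Y'$ from the core of tube $b$ to the core of tube $a$. Let $U_*\subset Y'$ be the union of $U_a'$ and the corresponding tube of its partner, if there is one. All these choices are made before $d$.

\medskip
\noindent{\bf Proof of Theorem \ref{main} in the irrational case:}

Let $\Pi$ be the set of
$$\pi=(a_1,\dots,a_n,\tau_1,\dots,\tau_k),\qquad 4\le a_1\le\dots\le a_n\le R-4,\quad\tau_j\in[0,1].$$
The structure $J_\pi$ is that of Section 3. The point $x_j(\pi)$ is the image of $(r_j,x(\tau_j))$.

Given $(\pi,{\cal C})\in{\cal M}$, lift the support of ${\cal C}$ to $W_j\times Y'$. Let $K_j$ be the connected component of the lift containing $(r_j,x(\tau_j))$. Let ${\cal P}_j\subset{\cal M}$ be the set of pairs for which $K_j$ meets $U_*$ at a set of heights of measure at least $R'/4$. Using a metric on ${\cal M}$, and taking the distance to the empty set to be $1$, put
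$$g_j={\rm dist}(\cdot,{\cal M}\setminus{\cal P}_j)-{\rm dist}(\cdot,{\cal P}_j).$$
Define a continuous map $\Phi:{\cal M}\to\Pi$ by sending $a_\nu$ to $a_\nu({\cal C})$, and $\tau_j$ to the point of $[0,1]$ nearest to $\tau_j-g_j$. Theorem \ref{fix} gives a balanced cycle ${\cal C}_R$ such that, for every $j$,
\begin{equation}\label{alt}
\begin{array}{l}
\tau_j=0\ \mbox{ if $(\pi,{\cal C}_R)$ is interior to }{\cal P}_j,\\
\tau_j=1\ \mbox{ if $(\pi,{\cal C}_R)$ is interior to }{\cal M}\setminus{\cal P}_j .
\end{array}
\end{equation}
Let $R\to\infty$, and pass to a subsequence as in Section 4, along which the $\tau_j$ also converge.

Say that floor $\alpha$ belongs to $W_j$ if $[h_\alpha-T,h_\alpha+T]$ meets $W_j$. We may assume that this does not depend on $R$. A floor belongs to at most one window. By (\ref{few}), only $O(d)$ windows contain a curve which is not low. By Proposition \ref{cost}, at most $2k/3+o(d^2)$ windows contain a low piece of cost at least $3$. Since $k\sim d^2[\omega]^2/2$, there is a window $W_j$ with neither.

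In the floors of this window, every curve $P$ is low. Either all its ends lie in rational tubes, or it is a cylinder with two irrational ends. Such a cylinder meets no other curve of its floor and has no double points. Indeed, it is covered by the limit of an annular piece, without nodes, so any such intersection would persist in the embedded curve $\Sigma_R$.

Each lift of such a cylinder to $Y'$ is again a cylinder. It is disjoint from the lifts of the $Z_i$. By (\ref{beta}), (\ref{bbeta}) and the choice of $\epsilon_0$, its class satisfies the hypothesis of Lemma \ref{alg}. So its two ends lie in the same tube or in partners.

Consequently, the lift of each floor of $W_j$ is the disjoint union of two closed parts. All ends of the first part lie in $U_*$, and no end of the second part does. Between the floors the cycle lies in the tubes. So for large $R$ the lifted support of ${\cal C}_R$ over $W_j$ is contained in two disjoint open sets $N_*$ and $N_0$. Outside a set of heights of bounded measure, $N_*$ lies over $U_*$ and $N_0$ is disjoint from $U_*$. The same two sets contain the lifted supports of all cycles near $(\pi,{\cal C}_R)$ in ${\cal M}$.

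Suppose that the limit of the $j$-th point lies in the first part. Then $K_j\subset N_*$ for all these nearby cycles. Their supports are connected, by Lemma \ref{dim}, and are not contained in the window. So $K_j$ reaches the boundary of $W_j$, and covers an interval of heights of length $R'/2$. Hence $(\pi,{\cal C}_R)$ is interior to ${\cal P}_j$, and $\tau_j=0$ by (\ref{alt}). The limit point then lies over the core of $b$. No low curve meets the $Z_i$, so the point lies on the cylinder over this core. That cylinder belongs to the second part, a contradiction.

Suppose instead that the limit point lies in the second part. Then $K_j\subset N_0$ for all nearby cycles, so none of them is in ${\cal P}_j$. By (\ref{alt}), $\tau_j=1$. The limit point then lies on the cylinder over the core of $a$, which belongs to the first part. This is again a contradiction.
\QED

\section{The Rational Case}

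We now assume that all essential orbits are rational. Then $\Delta\rho_i=0$ and $\beta_i(P)=b_i(v(P))$. Let $q\ge1$ be an upper bound for the $q_i$. We will find a curve of small energy whose ends have bounded degree, and show that it cannot leave the tubes.

The coordinate $z$ trivializes $\xi$ over the essential tubes. Let $c(P)$ be the corresponding relative Chern number of a curve $P$. Put
$$D(P)=-\chi(P)+\sum_{\rm ends}\max(m/q-1,0),$$
where $m$ is the degree of the end.

\begin{lemma}\label{adj}
For every curve $P$,
$$D(P)\le\sum_i(m_i^++m_i^-)\beta_i(P)-c(P)-\sum_i\rho_i(m_i^+-m_i^-).$$
\end{lemma}

\pf
The ends of $P$ form braids in the tubes. Let ${\rm wr}^\pm$ be their total writhes. The relative adjunction formula [Hu] gives
$$c(P)\le\chi(P)+Q(P)+{\rm wr}^+-{\rm wr}^- .$$
Here $Q(P)$ is the intersection number of two surfaces in the class of $P$ whose ends are disjoint trivial braids. Slide one surface far above the other. Then each meets only the cylindrical ends of the other, and we get
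$$Q(P)=-\sum_i(m_i^++m_i^-)w_i .$$

The writhe of a braid is the sum of the relative windings of all ordered pairs of distinct strands. By (\ref{wind}), ${\rm wr}^+\le\sum_i\rho_im_i^+(m_i^+-1)$. We claim that each positive end $z$ of degree $m$ improves this bound by at least $m/q_i-1$. This refinement is known from [Si], and we recall the argument.

The end contributes the winding numbers of
$$\delta_l=z(r,t+l)-z(r,t),\qquad l=1,\dots,m-1 .$$
If $q_i$ does not divide $m$, each of them is at most $m\rho_i-1/q_i$, which is enough. Suppose that $q_i$ divides $m$ and $l$. Then (\ref{asym}) applies to $\delta_l$. If its winding number were $m\rho_i$, the eigenfunction $\eta$ would have period $q_i$, because eigenfunctions of that period already span the plane with this winding number. But $\sum_{y=0}^{m-1}\delta_l(r,t+yl)=0$, which would give $\eta=0$. So each of these $m/q_i-1$ winding numbers is at most $m\rho_i-1$. This proves the claim.

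The negative ends are treated symmetrically. Substituting these bounds into the adjunction formula gives the lemma.
\QED

\noindent{\bf Proof of Theorem \ref{main} in the rational case:}

Fix $x_0\in Y$ outside all $N$ tubes, and put the $j$-th constraint at $(r_j,x_0)$. Apply Theorem \ref{fix} with $\Pi$ the simplex of positions $a_\nu$ and $\Phi=(a_\nu({\cal C}))$. This gives balanced cycles. Let $R\to\infty$.

We sum Lemma \ref{adj} with weights $e_P$. For $i\in S$, (\ref{lag}) and (\ref{beta}) give $\beta_i(P)=0$. For $i\notin S$, Proposition \ref{link} applies. So the first term on the right sums to $O(d^2)$.

The other two terms vanish on the $Z_i$. The last one telescopes to $O(L)$. The number $c(P)$ is the integral of a closed form on $Y$ in the class $c_1(V)|_Y$. By Lemma \ref{coh}, this form differs from a fixed multiple of $\Omega$ by the differential of a bounded form. Applying Stokes' theorem between two slices of length $O(L)$, we see that $\sum e_Pc(P)=O(L)$. Hence
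$$\sum_Pe_PD(P)\le Cd^2 .$$
We have $D(P)\ge-2$, and $D(P)\ge0$ unless $P$ is a plane or a sphere. Such curves are not low, so they contribute $O(d)$.

Let $P_j$ be a curve through the $j$-th point. These $k$ curves lie in distinct floors. So the sum of the numbers $\max(D(P_j),0)$ is $O(d^2)$, and the sum of the $E(P_j)$ is $O(d)$. Therefore one of them, which we call $P^d$, has $D\le C$ and $E\le C/d$. The total degree of the ends of a curve is at most $q(D+2)$. So for $P^d$ it is bounded by a constant $M$ independent of $d$.

Translate $P^d$ so that $0$ is the greatest height at which it has a point outside the $N$ open tubes. For $r>0$ we have $\phi(r)\le M$, since $d\lambda=0$ in the tubes. By (\ref{gron}), the area of $P^d$ over $[-1,1]$ is bounded independently of $d$.

Now let $d\to\infty$. The almost complex structures converge to the one defined by the unperturbed field $X_0$. A subsequence of the $P^d$ converges over $(-1,1)$ to a cycle of energy zero, which has a point outside the tubes. As in Proposition \ref{flux}, this cycle is a sum of cylinders over closed orbits of $X_0$. But the closed orbits of $X_0$ are $\gamma_1,\dots,\gamma_N$, and they lie in the tubes.

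This contradiction, together with Section 7, shows that Main Assumption (I) is false. Theorem \ref{main} follows, and with it Theorems \ref{mag} and \ref{stab}.
\QED

\end{document}
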